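\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{problem}[subsection]{Problem}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\title{Artin's conjecture for diagonal forms over $p$-adic function fields}
\author{Claude}
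\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Over the function field of a $p$-adic curve, every diagonal form of
degree $d$ prime to $p$ in more than $d^3$ variables has a nontrivial zero.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Artin conjectured that a form of degree $d$ in more than $d^2$ variables
over a $p$-adic field is isotropic, that is, has a nontrivial zero. This
fails in general, but Davenport and Lewis \cite{DL63} proved it for
diagonal forms over $\Q_p$. Our subject is the analogue of their theorem
one dimension higher; see \cite{CT09} and \cite{Pum20} for background.

\begin{problem}\label{prob}
Let $F$ be the function field of a curve over a finite extension of $\Q_p$.
Is every diagonal form
\[
 f=a_1X_1^d+\dots+a_NX_N^d,\qquad a_1,\dots,a_N\in F^\times,
\]
with $N>d^3$ isotropic over $F$?
\end{problem}

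For $d=2$ this asks whether $F$ has $u$-invariant $8$, which
Parimala and Suresh \cite{PS10} proved for odd $p$. For $d\geq3$ the
problem has, to our knowledge, remained open, even for $F=\Q_p(t)$ and
large $p$. We solve it in every degree prime to $p$.

\begin{theorem}\label{thm:main}
Let $K$ be a complete discretely valued field of characteristic zero
whose residue field $k$ is $C_i$ for an integer $i\geq1$, and let
$d\geq2$ be invertible in $k$. Let $F$ be a function field in one
variable over $K$. If $N>d^{i+2}$ and $a_1,\dots,a_N\in F^\times$, then
the $F$-points are Zariski dense in the hypersurface
\[
 X=\{a_1X_1^d+\dots+a_NX_N^d=0\}\subset\Pj^{N-1}_F.
\]
\end{theorem}

Here a field is $C_i$ if, for every $e$, all forms of degree $e$ in more
than $e^i$ variables over it are isotropic. Finite fields are $C_1$,
which gives the following.

\begin{corollary}\label{cor:padic}
Problem~\ref{prob} has a positive answer when $p\nmid d$. In this case,
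moreover, every diagonal form of degree $d$ with $d^3$ nonzero
coefficients represents every element of $F$.
\end{corollary}

For the second assertion, apply the density statement to $f-cX_0^d$.
As in the theorem of Davenport and Lewis, the bound is attained when
$d=p-1$. Indeed, the form
\[
 \sum_{0\leq\alpha,\beta,\gamma<d}t^\alpha p^\beta X_{\alpha\beta\gamma}^d
\]
is then anisotropic over $\Q_p(t)$, as one sees by reducing modulo $t$ and
then modulo $p$. We make no claim about degrees divisible by $p$ or about
forms that are not diagonal.

Theorem~\ref{thm:main} comes from a transfer principle that holds for an
arbitrary residue field.

\begin{theorem}\label{thm:transfer}
Let $K$ be a complete discretely valued field of characteristic zero with
residue field $k$, let $d\geq2$ be invertible in $k$, and let $F$ be a
function field in one variable over $K$. Let $f=\sum_{j=1}^Na_jX_j^d$ with
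$a_j\in F^\times$ and $N\geq2d+2$. There are a finitely generated
extension $F'/k$ of transcendence degree two and a diagonal form $f'$ over
$F'$, of degree $d$ in $N$ variables, with the following property: if $f'$
is isotropic, then the $F$-points are Zariski dense in
$\{f=0\}\subset\Pj^{N-1}_F$.
\end{theorem}

The bound also passes to two fields of analytic functions.

\begin{theorem}\label{thm:local}
Let $K$ be a finite extension of $\Q_p$ with ring of integers $\OO$, and
suppose that $p\nmid d$. Every diagonal form of degree $d$ in more than
$d^3$ variables over the fraction field of $\OO[[t]]$, or of the Tate
algebra $K\langle t\rangle$, is isotropic.
\end{theorem}

\subsection{History}
The following results are the closest to ours.
\begin{enumerate}[label=(\roman*)]
\item By the theory of Tsen, Lang \cite{Lan52} and Nagata \cite{Nag57}, an
extension of transcendence degree $m$ of a $C_i$ field is $C_{i+m}$. Thus
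function fields of curves over $\mathbb F_q((x))$ are $C_3$. This argument
does not apply over $\Q_p$, which is not $C_2$ \cite{Ter66}, and indeed is
not $C_i$ for any $i$ \cite{AKa81}.

\item The Ax--Kochen principle \cite{AK65} gives the bound $d^3$ over
$\Q_p(t)$ for forms whose coefficients are polynomials of bounded degree,
once $p$ is large in terms of $d$ and of that bound. It does not cover
all diagonal forms over any one field.

\item For $d=2$ and odd $p$, further proofs of the theorem of Parimala and
Suresh were obtained by patching, in the work of Harbater--Hartmann--Krashen
\cite{HHK09} and Colliot-Th\'el\`ene--Parimala--Suresh \cite{CTPS12}.
Leep \cite{Lee13}, using a theorem of Heath-Brown \cite{HB10}, treated all
$p$. The patching proofs use that a quadric is homogeneous under a rational
group, and Leep's proof uses Springer's theorem on extensions of odd degree.

\item For $d\geq3$, Pumpl\"un \cite{Pum20} showed, when the characteristics
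do not divide $d!$, that a diagonal form which is isotropic over all
completions of $F$ is isotropic over suitable patches. What is missing there
is the passage from the patches back to $F$. An approach through the circle
method was announced by Wooley; see \cite{CT09}.
\end{enumerate}

\subsection{Outline of the proof}
Let $\cC$ be a regular model of $F$, with reduced closed fibre $E$.
A vector $v$ is an \emph{approximate zero} of $f$ at a valuation if the
leading terms of $f(v)$ cancel. The proof has three steps.
\begin{enumerate}[label=(\arabic*)]
\item Near its nodes, $E$ lies on a regular surface over $k$. We copy $f$ to
that surface, solve it there by the Tsen--Lang theorem, and copy the
solution back. The result is an approximate zero at every monomial valuation
of $\cC$ (Section~\ref{sec:surface}). A comparison of the two characteristics
through leading terms also underlies Denef's proof \cite{Den16} of the
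Ax--Kochen theorem.

\item We write $F$ as a finite extension of $K(t)$ and correct $v$ in two
ways, to an exact zero over $|t|\leq\rho$ and to one over $|t|\geq\rho$
(Section~\ref{sec:lifting}). On $|t|=\rho$ these have the same leading terms,
and we prove that this makes them $R$-equivalent (Section~\ref{sec:close}).
For good reduction over a discrete valuation ring, that implication is
Koll\'ar's specialization theorem \cite{Kol04}. To treat bad reduction we use
his idea \cite{Kol99} of attaching curves defined over a finite extension at
a set of conjugate points. Tian and Zong \cite{TZ19} construct related curves
for isotrivial families over algebraically closed residue fields.

\item Two such $R$-equivalent points can be glued to a rational point
(Section~\ref{sec:gluing}). This replaces the group factorizations of
\cite{HHK09}, \cite{Meh19} and \cite{CHHKPS}; as in \cite{Meh19}, the overlap
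is a point of type~$3$. Given a very free curve $\gamma$ joining the two
points, we evaluate it at $ct^m$ with $m\gg0$. The result is very near
$\gamma(0)$ at one end of an annulus and very near $\gamma(\infty)$ at the
other, and a contraction removes the errors. Pulling a family back along the
graph of a high power, combined with a dilation in the manner of Quillen
\cite{Qui76}, is a technique that Liu \cite[Section~3]{Liu26} uses for
torsors. For the grafting of rational curves into complex analytic sections,
see \cite{DGX26}.
\end{enumerate}

\subsection{Notation and conventions}\label{ss:notation}
From now on $d\geq2$, $N\geq2d+2$, and $f=\sum_{j=1}^Na_jX_j^d$ has nonzero
coefficients. We write $X$ for the projective hypersurface $f=0$.
A \emph{zero} of $f$ is a nonzero vector $z$ with $f(z)=0$.

Let $w$ be an additive valuation, of any rank, on a field containing the
$a_j$. For a vector $v$, put
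\[
 \mu_w(v)=\min_j w(a_jv_j^d).
\]
A nonzero $v$ is an \emph{approximate zero} at $w$ if $w(f(v))>\mu_w(v)$.
A vector $v'$ is \emph{close} to $v$ at $w$ if $\mu_w(v'-v)>\mu_w(v)$.
Closeness is an equivalence relation on nonzero vectors and preserves $\mu_w$.
By the binomial formula, a vector close to an approximate zero is again an
approximate zero. The notation $(1+h)^{1/d}$ always refers to the binomial
series, whose coefficients lie in $\Z[1/d]$.

An \emph{analytic field} is a field of characteristic zero that is complete
for a nontrivial non-archimedean absolute value with countable value group.
It carries the valuation $-\log|\cdot|$, and extensions of analytic fields are
isometric. A real number $\rho>0$ is an \emph{irrational radius} for an analytic
field $\Omega$ if no positive power of $\rho$ lies in $|\Omega^\times|$.
By countability, irrational radii are dense.

Let $Y$ be a smooth, projective, geometrically connected variety over a
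field $L$. A morphism $\gamma\colon\Pj^1\to Y$ is \emph{very free} if
$H^1(\Pj^1,\gamma^*T_Y(-2))=0$, and $Y$ is \emph{separably rationally
connected} if it has such a morphism over $\overline L$. Finally,
\emph{$R$-equivalence} on $Y(L)$ is the equivalence relation generated by
$\gamma(0)\sim\gamma(\infty)$ for $L$-morphisms $\gamma\colon\Pj^1\to Y$.

\section{Preliminary results}\label{sec:prelim}

We use two standard properties of very free curves.

\begin{lemma}[{\cite[II.1.7, II.3.5 and IV.3.9]{Kol96}}]\label{lem:free}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item For a smooth projective morphism $Y\to S$, evaluation at $0$ and $\infty$
defines a morphism $\Hom_S(\Pj^1_S,Y)\to Y\times_SY$ that is smooth at every
very free curve in a fibre.
\item On a separably rationally connected variety over an algebraically
closed field, every point lies on a very free curve.
\end{enumerate}
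\end{lemma}

The next theorem holds over every large field. We need it only for
analytic fields.

\begin{theorem}[Koll\'ar {\cite[Theorem~23]{Kol04}}; see also \cite{Kol99}]
\label{thm:kollar}
Let $Y$ be a smooth projective separably rationally connected variety over
an analytic field $L$. For any two $R$-equivalent points $y,y'\in Y(L)$,
there is a very free $L$-morphism $\gamma\colon\Pj^1\to Y$ with
$\gamma(0)=y$ and $\gamma(\infty)=y'$.
\end{theorem}

The following computation is the reason for the assumption $N\geq2d+2$.
It allows residue characteristics smaller than $d$.

\begin{lemma}\label{lem:fermat}
Over a field in which $d$ is invertible, $X$ is smooth and separably
rationally connected.
\end{lemma}

\begin{proof}
Smoothness is clear. We may assume that the field is algebraically closed
and that all $a_j=1$. Choose $\eta$ with $\eta^d=-1$, put
$u_b=s_0^{d-b}s_1^b$, and consider
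\[
 \gamma=[u_0:\eta u_0:u_1:\eta u_1:\dots:u_d:\eta u_d:0:\dots:0]
 \colon\Pj^1\to X.
\]
The bundle $\gamma^*T_X$ is a quotient of the kernel $\mathcal E$ of the
surjection $(\gamma_j^{d-1})_j\colon\OO(d)^N\to\OO(d^2)$, and
\[
 H^1(\mathcal E(-2))=\operatorname{coker}
 \bigl(H^0(\OO(d-2))^N\to H^0(\OO(d^2-2))\bigr).
\]
The image contains the monomials in which $s_1$ has exponent $(d-1)b+c$,
where $0\leq b\leq d$ and $0\leq c\leq d-2$. These are all the exponents from
$0$ to $d^2-2$. Hence $\gamma$ is very free.
\end{proof}

\subsection{Functions on discs and annuli}\label{ss:rings}
Let $\Omega$ be an analytic field. For a closed interval
$I\subsetneq[0,\infty]$ meeting $(0,\infty)$, let $A_I$ be the Banach algebra
of Laurent series in $t$ over $\Omega$ that converge for $|t|\in I$. Negative
powers are excluded if $0\in I$, and positive powers if $\infty\in I$. The
norm is the supremum over $r\in I\cap(0,\infty)$ of the Gauss norms
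$|\sum c_\nu t^\nu|_r=\max|c_\nu|r^\nu$. These algebras are domains, and the
restriction maps between them are injective. By Weierstrass preparation
\cite[Chapter~8]{Ked10}, each element of $\Frac A_I$ is the product of an
element of $A_I$ and an element of $\Omega(t)$.

Fix an irrational radius $\rho$. Then $H=A_{[\rho,\rho]}$ is an analytic
field. It contains
\[
 M_-=\bigcup_{r>\rho}\Frac A_{[0,r]},\qquad
 M_+=\bigcup_{r<\rho}\Frac A_{[r,\infty]},\qquad
 \cA=\bigcup_JA_J,
\]
where $J$ runs over the intervals with $\rho$ in their interior. For a tuple
of variables $x$, put
\[
 \cA\{x\}=\bigcup_{J,\ \epsilon>0}A_J\langle x/\epsilon\rangle,
\]
where $A_J\langle x/\epsilon\rangle$ consists of the power series that converge
on the closed polydisc of radius $\epsilon$. The rings $\cA$ and $\cA\{x\}$
are local rings of Berkovich affine spaces. The first is a field containing
$M_\pm$; as a valued field it is henselian, with completion $H$. The second
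is a henselian local ring with residue field $\cA$. See
\cite[Theorems~2.1.5 and~2.3.3]{Ber93}. In particular, a smooth $\cA$-scheme
with an $H$-point has an $\cA$-point.

\section{Gluing along a circle}\label{sec:gluing}

This section proves the gluing statement that we will apply twice, once in
each of the next two sections. We keep the notation of \S\ref{ss:rings}. For
$\lambda\in\Omega$ with $|\lambda|<\rho$, expansion at $\lambda$ embeds $M_-$
in $\Omega((t-\lambda))$.

\begin{proposition}\label{prop:gluing}
Let $Y$ be a smooth projective separably rationally connected variety over
$\Omega(t)$. Suppose that $\sigma_-\in Y(M_-)$ and $\sigma_+\in Y(M_+)$ are
$R$-equivalent in $Y(H)$. Then there is a point $\sigma\in Y(\Omega(t))$.
Given finitely many $\lambda\in\Omega$ with $|\lambda|<\rho$, we may take
$\sigma$ to lie in prescribed $(t-\lambda)$-adic neighbourhoods of
$\sigma_-$ in the sets $Y(\Omega((t-\lambda)))$.
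\end{proposition}

\begin{proof}
Put $n=\dim Y$.

\emph{Step 1: analytic charts at the two points.}
Since $Y$ is smooth, $\sigma_-$ factors through an affine open
$Y_-\subset Y$ that is a principal open of a hypersurface
$G(u,\omega)=0$ in $\A^n\times\A^1$, with $\partial G/\partial\omega$
invertible on $Y_-$. Thus $u\colon Y_-\to\A^n$ is \'etale. Write
$\sigma_-=(u_0,\omega_0)$, with coordinates in $\Frac A_{[0,r_1]}$ for some
$r_1>\rho$. For $x=(x_1,\dots,x_n)$, Taylor's formula gives
\[
 G(u_0+\delta^2x,\ \omega_0+\delta y)
 =\delta\,\frac{\partial G}{\partial\omega}(\sigma_-)\,
  \bigl(y+\delta P(\delta,x,y)\bigr),
\]
where $P$ is a polynomial over $\Frac A_{[0,r_1]}$ and $P(\delta,0,0)=0$.
Take $\delta\in\Omega[t]\setminus\{0\}$ sufficiently divisible, and scale it
by a small constant. Then the coefficients of $\delta P(\delta,x,y)$, as a
polynomial in $x$ and $y$, lie in $A_{[0,r_1]}$ and have norm less than $1$.
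The equation $y=-\delta P(\delta,x,y)$ therefore has a solution
$y(x)\in A_{[0,r_1]}\langle x\rangle$ of norm at most $1$ with $y(0)=0$. Put
\begin{equation}\label{eq:chart}
 \sigma_-(x)=\bigl(u_0+\delta^2x,\ \omega_0+\delta y(x)\bigr).
\end{equation}
If $Y_-$ is defined in the hypersurface by $G_1\neq0$, the same kind of choice
of $\delta$ ensures that $G_1(\sigma_-(x))/G_1(\sigma_-)$ is a unit of
$A_{[0,r_1]}\langle x\rangle$. So $\sigma_-(x)$ is a point of $Y_-$ over the ring
obtained from $A_{[0,r_1]}\langle x\rangle$ by inverting the nonzero
polynomials in $t$. We also take $\delta$ divisible by a high power of each
$t-\lambda$.

Using $t^{-1}$ in place of $t$, we construct in the same way a family
$\sigma_+(x)$ from $A_{[r_2,\infty]}\langle x\rangle$, for some $r_2<\rho$.

\emph{Step 2: curves joining the charts.}
By Lemma~\ref{lem:free}(a), the very free curves from $\sigma_-$ to $\sigma_+$
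are parametrized by a smooth $\cA$-scheme. It has an $H$-point by
Theorem~\ref{thm:kollar}, hence an $\cA$-point $\gamma$. Let $x_-$ and $x_+$ be
two $n$-tuples of variables. Since $\cA\{x_-,x_+\}$ is henselian, the same lemma
lifts $\gamma$ to a morphism $\Gamma\colon\Pj^1\to Y$ over this ring with
\[
 \Gamma(0)=\sigma_-(x_-),\qquad\Gamma(\infty)=\sigma_+(x_+).
\]
Let $s$ be a further variable. The point $\Gamma(s)$, over the local ring
$\cA\{x_-,x_+,s\}$, factors through $Y_-$. As $\delta$ is invertible in $\cA$,
we may write $u(\Gamma(s))=u_0+\delta^2(x_-+s\Psi_-)$ with
$\Psi_-\in\cA\{x_-,x_+,s\}^n$. The points $\Gamma(s)$ and
$\sigma_-(x_-+s\Psi_-)$ have the same image under the \'etale map $u$ and agree
at the closed point, so they are equal. Arguing likewise at infinity, we get
\begin{equation}\label{eq:ends}
 \Gamma(s)=\sigma_-(x_-+s\Psi_-),\qquad
 \Gamma(s^{-1})=\sigma_+(x_++s\Psi_+).
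\end{equation}

These data involve finitely many germs, so we may spread them out. We obtain
an interval $J=[r,r']$ with $r_2\leq r<\rho<r'\leq r_1$ and all
$|\lambda|<r$, and constants $C\geq1$ and $0<\epsilon\leq1/C$, such that the
following hold. The morphism $\Gamma$ is defined over
$A_J\langle x_-/\epsilon,x_+/\epsilon\rangle$ after inverting the nonzero
polynomials in $t$. The entries of $\Psi_\pm$ lie in
$A_J\langle x_-/\epsilon,x_+/\epsilon,s/\epsilon\rangle$ and have norm at
most $C$. The identities \eqref{eq:ends} hold over the corresponding
localization of that ring.

\emph{Step 3: the graph of a high power.}
Fix $0<\theta<\epsilon/C$. For $m\gg0$ there is a $c\in\Omega^\times$ such
that $g=ct^m$ satisfies
\[
 |g|_r\leq\theta,\qquad|g^{-1}|_{r'}\leq\theta.
\]
Indeed, it suffices to keep $|c|\rho^m$ in a fixed compact subset of
$(0,\infty)$. Let $\xi=(\xi_-,\xi_+)\in A_J^{2n}$ have norm at most
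$\epsilon$. The two error terms
\[
 e_-(\xi)=g\,\Psi_-(\xi,g)\in A_{[r,r]}^n,\qquad
 e_+(\xi)=g^{-1}\,\Psi_+(\xi,g^{-1})\in A_{[r',r']}^n
\]
have norm at most $\theta C<\epsilon$, and they are Lipschitz in $\xi$ with
constant $\theta C/\epsilon<1$. The part of a Laurent series involving negative
powers defines a map $[\,\cdot\,]_{<0}\colon A_{[r,r]}\to A_J$ of norm at
most $1$. Similarly we have $[\,\cdot\,]_{>0}\colon A_{[r',r']}\to A_J$. Hence
\[
 \xi\longmapsto\bigl(-[e_-(\xi)]_{<0},\ -[e_+(\xi)]_{>0}\bigr)
\]
is a contraction of the closed ball of radius $\epsilon$ in $A_J^{2n}$.
Let $\xi$ be its fixed point. Then
\[
 \alpha_-=\xi_-+e_-(\xi)\in A_{[0,r]}^n,\qquad
 \alpha_+=\xi_++e_+(\xi)\in A_{[r',\infty]}^n,
\]
and both have norm at most $1$. Write $\Gamma_\xi$ for the specialization of
$\Gamma$ at $x_\pm=\xi_\pm$. By \eqref{eq:ends}, the three points
\[
 \sigma_-(\alpha_-)\in Y(\Frac A_{[0,r]}),\qquad
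 \Gamma_\xi(g)\in Y(\Frac A_J),\qquad
 \sigma_+(\alpha_+)\in Y(\Frac A_{[r',\infty]})
\]
agree on the circles $|t|=r$ and $|t|=r'$.

\emph{Step 4: algebraization.}
The three points lie in $Y_-$, and each coordinate on $Y_-$ gives a
compatible triple of meromorphic functions. After multiplication by a nonzero
polynomial, the triple lies in
$A_{[0,r]}\times A_J\times t^\nu A_{[r',\infty]}$ for some $\nu$. Its members
are then one and the same Laurent series, which must be a polynomial.
Thus the three points come from a point $\sigma\in Y(\Omega(t))$. By
\eqref{eq:chart}, the coordinates of $\sigma$ and $\sigma_-$ differ by elements
of $\delta A_{[0,r]}$. This gives the approximation at each $\lambda$.
\end{proof}

We will apply the proposition to Weil restrictions. Let $L/\Omega(t)$ be a
finite extension and let $f$ be defined over $L$. The variety
$Y=\Res_{L/\Omega(t)}X$ is geometrically a product of diagonal hypersurfaces.
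By Lemma~\ref{lem:fermat}, it is smooth, projective and separably rationally
connected. Moreover, $L\otimes_{\Omega(t)}H$ is a finite product of analytic
fields $H'$. By the universal property of $Y$, two points of
$Y(H)=\prod X(H')$ are $R$-equivalent as soon as their components are.

\section{Close zeros and $R$-equivalence}\label{sec:close}

We now show that the leading terms of a zero determine its
$R$-equivalence class.

\begin{proposition}\label{prop:close}
Let $f$ be defined over an analytic field $\Omega$ in which $|d|=1$. Two close
zeros $z,z'\in\Omega^N$ of $f$ define $R$-equivalent points of $X(\Omega)$.
\end{proposition}

Fix $f$ and $z$. Call an analytic extension $\Omega'$ of $\Omega$ \emph{good}
if every zero of $f$ over $\Omega'$ that is close to $z$ is $R$-equivalent to
$z$ in $X(\Omega')$. We have to prove that $\Omega$ itself is good, and we do
so by descent.

\begin{lemma}\label{lem:descent}
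Let $Q\in\Omega[s]$ be a nonconstant monic separable polynomial. Suppose that
its roots, and the differences of its distinct roots, all have the same
absolute value $\beta>0$. If every analytic extension of $\Omega$ containing a
root of $Q$ is good, then $\Omega$ is good.
\end{lemma}

\begin{proof}
Write $\|v\|=\max_j|a_jv_j^d|$, and let $z'\in\Omega^N$ be a zero close to $z$.
We first join $z$ to $z'$ by an analytic disc. Choose $r>1$ with
$r^d\|z'-z\|<\|z\|$, and an index $l$ with $|a_lz_l^d|=\|z\|$. Put
$z_j(t)=z_j+t(z_j'-z_j)$ for $j\neq l$. Then
\[
 -\sum_{j\neq l}a_jz_j(t)^d=a_lz_l^d\,(1+h(t))
\]
for a polynomial $h$ with $h(0)=0$. The coefficient of $t^m$ in $h$ has absolute
value at most $(\|z'-z\|/\|z\|)^{m/d}$, so $|h|_r<1$. Setting
$z_l(t)=z_l(1+h(t))^{1/d}$, we get a zero $z(t)\in A_{[0,r]}^N$ with $z(0)=z$.
The elements $z_l(1)/z_l$ and $z_l'/z_l$ both reduce to $1$ and have the same
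$d$-th power. Since $|d|=1$, they are equal, and so $z(1)=z'$.

Choose an irrational radius $\rho\in(1,r)$. Over the resulting field $H$, the
zero $z(t)$ is close to $z$. Make $\Omega(s)$ a finite extension of
$\Omega(t)$ by setting
\[
 t=Q(0)/Q(s).
\]
In each factor $H'$ of $\Omega(s)\otimes_{\Omega(t)}H$ we have $|t|>1$, and
therefore $|Q(s)|<\beta^{\deg Q}$. So $s$ is at distance less than $\beta$
from some root of $Q$. By Krasner's lemma that root lies in $H'$. Thus $H'$ is
good, and $z(t)$ is $R$-equivalent to $z$ in $X(H')$.

Apply Proposition~\ref{prop:gluing} to
$Y=\Res_{\Omega(s)/\Omega(t)}X_{\Omega(s)}$, with $\sigma_-=z(t)$, with
$\sigma_+=z$, and with approximation at $\lambda=0,1$. It gives a point of
$X(\Omega(s))$, that is, a morphism $\sigma\colon\Pj^1_\Omega\to X$, which takes
the same value as $z(t)$ at every point above $t=0$ or $t=1$. The point
$s=\infty$ lies above $t=0$, and $s=0$ lies above $t=1$. Hence
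$\sigma(\infty)=z$ and $\sigma(0)=z'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:close}]
We use induction on the number of coefficients $a_j$ that are not $d$-th
powers, treating all analytic fields at once. If $a_j$ is such a coefficient,
then $Q=s^d-a_j$ satisfies the condition on roots in Lemma~\ref{lem:descent},
because $|d|=1$. The extensions containing a root of $Q$ are good by induction,
so $\Omega$ is good.

If all the $a_j$ are $d$-th powers, we rescale so that all $a_j=1$ and
$\max|z_j|=1$. Then $X$ has a smooth projective model over $\Z[1/d]$, and zeros
close to $z$ have the same reduction $\bar z$ as $z$. Let $\kappa$ be the
residue field of $\Omega$. By Lemmas~\ref{lem:free} and~\ref{lem:fermat}, the
very free curves $\bar\gamma$ in $X_\kappa$ with $\bar\gamma(0)=\bar z$ form a
nonempty smooth $\kappa$-scheme. One of them is therefore defined over a
finite separable extension $\kappa'/\kappa$. Let $Q$ be a monic lift of the
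minimal polynomial of a nonzero primitive element of $\kappa'$. It satisfies
the condition on roots in Lemma~\ref{lem:descent}, with $\beta=1$.

It remains to see that an analytic extension $\Omega'$ containing a root of $Q$
is good. Its residue field contains $\kappa'$. Lift $\bar\gamma(\infty)$ to a
point $y\in X(\Omega')$. Let $z'$ be a zero over $\Omega'$ that is close to $z$.
By Lemma~\ref{lem:free}(a) and Hensel's lemma, $\bar\gamma$ lifts to a curve
from $z'$ to $y$, and also to a curve from $z$ to $y$. So $z'$ and $z$ are
$R$-equivalent.
\end{proof}

\section{Lifting approximate zeros}\label{sec:lifting}

In this section and the next, $K$, $k$, $F$ and $f$ are as in
Theorem~\ref{thm:transfer}. Let $\OO$ be the valuation ring of $K$, with
uniformizer $\varpi$. We show that it is enough to solve $f=0$ to first order
at the monomial valuations of a suitable model.

\subsection{The model and its monomial valuations}\label{ss:model}
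By resolution for excellent surfaces \cite{Lip78} and embedded resolution of
curves, $F$ has a regular, flat, projective model $\cC$ over $\OO$ with a strict
normal crossings divisor $D$ that contains the reduced closed fibre $E$ and the
supports of the divisors of the $a_j$. The curve $E$ is connected, since
$\OO$ is complete. We call the intersection points of its components
\emph{nodes}. After blowing up closed points, we may assume that each component
of $E$ contains a node and that two components meet in at most one point.
No horizontal component of $D$ passes through a node.

Let $P$ be a node, with residue field $\kappa(P)$, and let $\pi_1,\pi_2$ be local
equations of the two components through it. For coprime integers
$\alpha,\beta\geq0$, there is a discrete valuation $w$ of $F$ whose ideal
$\{w\geq e\}$ in $\OO_{\cC,P}$ is generated by the $\pi_1^a\pi_2^b$ with
$a\alpha+b\beta\geq e$. These are the \emph{monomial valuations} at $P$.
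Writing $T_1,T_2$ for the initial forms of $\pi_1,\pi_2$, we have
\begin{equation}\label{eq:graded}
 \gr_w\OO_{\cC,P}=
 \begin{cases}
  \kappa(P)[T_1,T_2]&\text{if }\alpha,\beta>0,\\
  (\OO_{\cC,P}/\pi_1)[T_1]&\text{if }(\alpha,\beta)=(1,0),
 \end{cases}
\end{equation}
and symmetrically if $(\alpha,\beta)=(0,1)$. On a model obtained from $\cC$ by
repeatedly blowing up nodes, the valuation of each component of the closed fibre
is a monomial valuation of $\cC$.

\begin{proposition}\label{prop:lifting}
If some $v\in F^N$ is an approximate zero of $f$ at every monomial valuation,
then $X(F)$ is Zariski dense in $X$.
\end{proposition}

\begin{proof}
Fix a nonempty open $U\subset X$. We will find a point of $U(F)$. Put
$\tau_j=a_jv_j^d$.

\emph{Step 1: preparing the model.}
A horizontal prime divisor on $\cC$ is finite over $\OO$, and its normalization
is the spectrum of a discrete valuation ring. If it passes through a node,
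blowing up that node performs one step of the subtractive Euclidean algorithm on
the orders of $\pi_1$ and $\pi_2$ in this ring. So after finitely many blow-ups
at nodes, no horizontal component of the divisor of a nonzero $v_j$ or of a
nonzero $\tau_j-\tau_l$ passes through a node. We keep the notation $\cC,D,E$
for the new model. The vector $v$ is an approximate zero at the valuation $w_s$
of each component $E_s$ of $E$.

At a node, each nonzero $v_j$ or $\tau_j$ is now a unit times a Laurent monomial
in $\pi_1,\pi_2$. The nonzero $\tau_j$ are totally ordered by divisibility there.
Otherwise some $\tau_j-\tau_l$ would have a factor $u\pi_1^a-u'\pi_2^b$, with
units $u,u'$ and $a,b>0$, and hence a horizontal zero through the node.

For each $s$, choose an index $l(s)$ minimizing $w_s(\tau_l)$. By weak
approximation, choose $e_s\in F$ with $\sum_se_s=1$ such that $e_s$ is very near
$1$ at $w_s$ and very near $0$ at the other $w_{s'}$. Put
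\[
 h_j=\sum_{s:\ l(s)=j}e_s\,f(v)/\tau_j,
\]
an empty sum being zero. For sufficiently good approximations,
\begin{equation}\label{eq:h}
 \sum_j\tau_jh_j=f(v),\qquad w_s(h_j)>0\quad\text{for all $s$ and $j$}.
\end{equation}
The polar divisors of the $h_j$ are horizontal, so they meet $E$ in a finite set.

There is a finite morphism $t\colon\cC\to\Pj^1_\OO$ for which
$\mathcal P=E\cap\{t=0\}$ contains this set. To see this, choose a section of a
power of an ample line bundle that vanishes on the set but on no component of
$E$. Choose a second section with no zero in common with the first on $E$,
and hence on $\cC$. Then let $t$ be the ratio of suitable powers of the two.
The morphism $t$ is flat, since its source and target are regular surfaces.
Put $Y=\Res_{F/K(t)}X$. We use \S\ref{ss:rings} with $\Omega=K$ and an irrational
radius $\rho<1$, which we take near enough to $1$ for the finitely many
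conditions below.

\emph{Step 2: a zero over $|t|\geq\rho$.}
Let $\chi_j(Z)$ be the characteristic polynomial of $h_j$ over $K(t)$. Its
nonleading coefficients are regular near $\Pj^1_k\setminus\{0\}$ in
$\Pj^1_\OO$, and they vanish along that curve by \eqref{eq:h}. Each is therefore
of the form $\varpi g_1/(1+\varpi g_2)$ with $g_1,g_2\in\OO[t^{-1}]$. For some
$r<1$, they all lie in $A_{[r,\infty]}$ and have norm less than $1$. Then $Z$ is
topologically nilpotent in the Banach algebra $A_{[r,\infty]}[Z]/(\chi_j)$, so
$(1-Z)^{1/d}$ converges there. For $\rho>r$, the substitution $Z\mapsto h_j$
gives a unit $(1-h_j)^{1/d}$ of $F\otimes_{K(t)}M_+$. This unit reduces to $1$ in
every factor $H'$ of $F\otimes_{K(t)}H$. By \eqref{eq:h},
\[
 \sigma_+=\bigl(v_j(1-h_j)^{1/d}\bigr)_j
\]
is a zero of $f$. It defines a point of $Y(M_+)$ and is close to $v$ over
every $H'$.

\emph{Step 3: a zero over $|t|\leq\rho$.}
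Put $\Phi=\Frac\OO[[t]]\subset M_-$ and $F_P=\Frac\widehat\OO_{\cC,P}$. Then
\[
 F\otimes_{K(t)}\Phi=\prod_{P\in\mathcal P}F_P.
\]
Let $\nu$ be the rank two valuation of $\Phi$ obtained by composing the
$\varpi$-adic valuation with the $t$-adic valuation of $k((t))$. Fix
$P\in\mathcal P$. Choose regular parameters $\pi_1,\pi_2$ at $P$ such that,
locally, $D\subset\{\pi_1\pi_2=0\}$ and $\pi_1=0$ is a component of $E$. The
extensions of $\nu$ to $F_P$ are the rank two valuation $w$ given by the flag
$(\pi_1)\subset(\pi_1,\pi_2)$ and, if $P$ is a node, the one given by
$(\pi_2)\subset(\pi_1,\pi_2)$. Each refines some $w_s$, so $v$ is an approximate
zero at each.

Let $\Lambda$ be the set of indices minimizing $w(\tau_j)$, and fix
$l\in\Lambda$. For $j\notin\Lambda$ put $v_j^P=0$. For $j\in\Lambda$, let $v_j^P$
be a unit of $\OO_{\cC,P}$ times a Laurent monomial in $\pi_1,\pi_2$ such that
$w(v_j-v_j^P)>w(v_j)$; at a node, take $v_j^P=v_j$. Then $v^P$ is close to $v$
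at $w$. At a node, $\Lambda$ consists of the indices for which $\tau_j$ is
minimal for divisibility. It is thus the same set for both flags, and $v^P$ is
close to $v$ at both.

Now add elements of $(\pi_1\pi_2)^m\OO_{\cC,P}$, with $m\gg0$, to the coordinates
$v_j^P$ with $j\neq l$. This preserves closeness. The affine cone over
$X\setminus U$ has dimension at most $N-2$, so we can arrange that
$(v_j^P)_{j\neq l}$ lies outside the closure of its projection to $\A^{N-1}$.

All the quotients $a_j(v_j^P)^d/a_l(v_l^P)^d$ lie in $\OO_{\cC,P}$. Their sum
$h_P$ lies in the maximal ideal, because $v^P$ is an approximate zero at $w$.
Multiplying $v_l^P$ by $(1-h_P)^{1/d}\in\widehat\OO_{\cC,P}$ produces a zero
$z^P\in F_P^N$. It defines a point of $U(F_P)$, and the elements
\begin{equation}\label{eq:small}
 a_j(z_j^P-v_j)^d/\tau_l,\qquad 1\leq j\leq N,
\end{equation}
have positive value at every extension of $\nu$ to $F_P$. Together, the $z^P$
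define a point $\sigma_-\in Y(\Phi)\subset Y(M_-)$.

We claim that $\sigma_-$ is close to $v$ over every $H'$ when $\rho$ is near $1$.
If a nonzero $g\in\OO[[t]]$ has $\nu(g)=\nu(\varpi^at^b)$, then
$|g|_\rho=|\varpi|^a\rho^b$ for all $\rho<1$ near $1$. So any given $g\in\Phi$
with $\nu(g)>0$ satisfies $|g|_\rho<1$ for $\rho$ near $1$. This applies to the
nonleading coefficients of the characteristic polynomials over $\Phi$ of the
elements \eqref{eq:small}. Those elements therefore have absolute value less
than $1$ in each factor of $F_P\otimes_\Phi H$, which proves the claim.

\emph{Step 4: gluing.}
Over each $H'$, the zeros $\sigma_-$ and $\sigma_+$ are close to $v$ and hence to
each other. By Proposition~\ref{prop:close}, they are $R$-equivalent in $Y(H)$.
The point $\sigma_-$ lies in the open subscheme $\Res_{F/K(t)}U$ of $Y$.
Proposition~\ref{prop:gluing}, with approximation at $\lambda=0$, gives a
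$K(t)$-point of this open subscheme. That is a point of $U(F)$.
\end{proof}

\section{A surface over the residue field}\label{sec:surface}

It remains to produce an approximate zero. We return to the model $\cC$ of
\S\ref{ss:model} and build a surface over $k$ with the same graded rings at the
monomial valuations.

Let $R$ be the semilocal ring of $\cC$ at the nodes. It is a regular semilocal
domain, hence factorial. Choose prime elements $\pi_1,\dots,\pi_m$ defining the
components $E_1,\dots,E_m$ of $E$. After multiplying $f$ by a power of $\varpi$,
we may write
\[
 a_j=u_j\pi^{n_j},\qquad u_j\in R^\times,\quad n_j\in\Z_{\geq0}^m,
\]
in multi-index notation. The $k$-algebra $B=R/(\pi_1\cdots\pi_m)$ is the
semilocal ring of $E$ at the nodes. Its spectrum is connected, because $E$ is
connected and every node has been retained.

\begin{lemma}\label{lem:surface}
There are a regular semilocal domain $R'$, essentially of finite type over $k$,
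and a surjection $R'\to B$ that induces a bijection on maximal ideals and an
isomorphism on the cotangent space at each of them. The field $F'=\Frac R'$ has
transcendence degree two over $k$.
\end{lemma}

\begin{proof}
Embed an affine open of $E$ containing the nodes in some $\A^e_k$. Then $B=S/I$,
where $S$ is the semilocal ring of $\A^e_k$ at the nodes. At every maximal ideal
$\fm$ of $S$, the ring $B$ has embedding dimension two, so the image of $I$ in
$\fm/\fm^2$ has dimension $e-2$. By the Chinese remainder theorem, there are
$g_1,\dots,g_{e-2}\in I$ that form a basis of this image for every $\fm$. The
ring $R'=S/(g_1,\dots,g_{e-2})$ is regular of dimension two at each maximal
ideal. Its spectrum is connected, since all its closed points lie on
$\Spec B$. So it is a domain. Its residue fields at the maximal ideals are
finite over $k$, which gives the transcendence degree.
\end{proof}

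Say that $c\in R$ and $c'\in R'$ \emph{match} if they have the same image in $B$.
Choose $\pi_s'$ and $u_j'$ in $R'$ matching $\pi_s$ and $u_j$. The $u_j'$ are
units. Put
\[
 a_j'=u_j'\pi'^{\,n_j},\qquad f'=\sum_ja_j'X_j^d.
\]

Consider a node, say $P\in E_1\cap E_2$. Then $\pi_1',\pi_2'$ are regular
parameters of $R'_P$, and the other $\pi_s'$ are units there. The surjection
$R'_P/\pi_1'\to B_P/\pi_1=R_P/\pi_1$ of discrete valuation rings is an
isomorphism. In particular, the valuation of $F'$ defined by $\pi_1'$ at $P$ is
the one attached to the kernel of $R'\to k(E_1)$, so it is the same for all
nodes on $E_1$. A monomial valuation $w$ of $F$ at $P$ has a counterpart on
$F'$, with the same weights on $\pi_1',\pi_2'$, which we also denote by $w$.
Formula \eqref{eq:graded} and its analogue for $R'$ give an isomorphism
\begin{equation}\label{eq:iso}
 \gr_wR_P\simeq\gr_wR'_P.
\end{equation}
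If $c$ and $c'$ match, it identifies the classes of $c\pi^n$ and $c'\pi'^{\,n}$
in degree $w(\pi^n)$. Thus it identifies the initial forms of $a_j$ and $a_j'$.

\begin{lemma}\label{lem:copy}
For every nonzero $b'\in R'$ there is a nonzero $b\in R$ such that, at every
node and for every monomial valuation $w$ there, \eqref{eq:iso} identifies the
initial forms of $b$ and $b'$.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset R'$ be generated by the monomials $\pi'^{\,n}$ that satisfy
$w(\pi'^{\,n})\geq w(b')$ for all monomial valuations $w$ at all nodes. We claim
that $b'\in\mathfrak a$. This can be checked at a node, say $P\in E_1\cap E_2$.

Choose coefficient fields for the completions of $R'$ at the nodes, and expand
$b'$ as a power series at each. By faithful flatness, $b'$ lies in the ideal of
$R'_P$ generated by the monomials $\pi_1'^{\,a}\pi_2'^{\,c}$ that occur in its
expansion at $P$. Each of these satisfies the required inequalities at $P$.
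It suffices to show that
\[
 M=\pi_1'^{\,a}\pi_2'^{\,c}\prod_{s\geq3}\pi_s'^{\,e}
\]
satisfies them at every other node $Q$ when $e\gg0$. If $Q$ lies on neither
$E_1$ nor $E_2$, this is clear. It cannot lie on both, so suppose, say, that
$Q\in E_1\cap E_3$. Let $a_0$ be the order of $b'$ along $E_1$. Then $a\geq a_0$,
and some monomial $\pi_1'^{\,a_0}\pi_3'^{\,e_0}$ occurs in the expansion of $b'$
at $Q$. For $e\geq e_0$, this monomial divides $M$ in $R'_Q$. The claim follows.

We may therefore write $b'=\sum_nc_n'\pi'^{\,n}$, a finite sum in which
$w(\pi'^{\,n})\geq w(b')$ for all $n$ and $w$. Choose $c_n\in R$ matching $c_n'$,
and put $b=\sum_nc_n\pi^n$. For each $w$ we have $w(b)\geq w(b')$, and
\eqref{eq:iso} identifies the classes of $b$ and $b'$ in degree $w(b')$, term
by term. The class of $b'$ is nonzero, so both classes are the initial forms.
\end{proof}

\begin{proposition}\label{prop:approx}
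If $f'$ is isotropic over $F'$, then some $v\in F^N$ is an approximate zero of
$f$ at every monomial valuation.
\end{proposition}

\begin{proof}
Clear denominators to obtain a zero $v'\in R'^N$ of $f'$. Put $v_j=0$ if
$v_j'=0$, and otherwise let $v_j$ correspond to $v_j'$ as in
Lemma~\ref{lem:copy}. Let $w$ be a monomial valuation. The terms $a_jv_j^d$ and
$a_j'v_j'^{\,d}$ have the same values at $w$ and corresponding initial forms.
Since $f'(v')=0$, the initial forms of the terms of least value add up to zero.
Hence $w(f(v))>\mu_w(v)$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Take $F'$ and $f'$ as in Section~\ref{sec:surface}. If $f'$ is isotropic,
Proposition~\ref{prop:approx} supplies a vector to which
Proposition~\ref{prop:lifting} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $N\geq d^3+1\geq2d+2$, so Theorem~\ref{thm:transfer} applies. The field
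$F'$ has transcendence degree two over the $C_i$ field $k$. It is therefore
$C_{i+2}$ by \cite{Lan52} and \cite{Nag57}, and $f'$ is isotropic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Weierstrass preparation, a nonzero element of $\OO[[t]]$ or of
$K\langle t\rangle$ is the product of an element of $K[t]$ and a unit $1+h$.
Here $h\in t\OO[[t]]$ in the first case, and $|h|_1<1$ in the second. In both
cases $(1+h)^{1/d}$ converges. After rescaling the variables, we may thus assume
that the diagonal form has coefficients in $K(t)$, and
Corollary~\ref{cor:padic} applies.
\end{proof}

\end{document}
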